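\documentclass{article}
\usepackage[margin=1.0in]{geometry}
\usepackage{amsfonts,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\title{The largest systems of biangular and multiangular lines with prescribed angles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Fix any $s$ angles. We prove that, for all sufficiently large $d$, the number of lines in $\R^d$ forming only these angles is at most half the number of integer solutions of $x_0^2+2x_1^2+\dots+2x_{d-1}^2=2s+1$. The bound is attained for exactly one set of angles and by exactly one line system. The case $s=1$ is the bound $2d-2$ of Balla, Dr\"axler, Keevash and Sudakov for equiangular lines. For $s=2$ the result shows that the $2(d-1)(d-2)$ biangular lines of Ganzhinov and Sz\"oll\H{o}si form the largest system with prescribed angles. We also determine the maximum when one of the angles is a right angle. As a consequence, for fixed $s$ and large $d$, no integral lattice of rank $d$ has more vectors of squared length $s$ than $\Z^d$. The main step is a Euclidean analogue of the Deza--Erd\H{o}s--Frankl theorem on set systems.
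\end{abstract}

\section{Introduction}

How many lines through the origin can form only a few different angles? We represent lines in $\R^d$ by unit vectors. The \emph{angle set} of a line system consists of the numbers $|\ip xy|$, where $x$ and $y$ represent different lines. For a finite set $A\subset[0,1)$, let $N_A(d)$ be the largest cardinality of a line system in $\R^d$ whose angle set is contained in $A$. The cases $|A|=1$ and $|A|=2$ are those of \emph{equiangular} and \emph{biangular} lines.

If $|A|=s$, the absolute bound \cite{DGS} gives $N_A(d)\le\binom{d+2s-1}{2s}$. Large systems often have angles that change with the dimension. Examples are de Caen's equiangular lines \cite{dC} and the optimal packings of Ganzhinov \cite{G}, which consist of $d(d+2)$ lines with angle set $\{0,\sqrt{2/(d+1)}\}$ for $d=2^{2k+1}-1$.

The problem in which the angles are prescribed and the dimension grows goes back to Lemmens and Seidel \cite{LS}. It is well understood for one angle. Bukh \cite{Bu} proved a linear bound. Balla, Dr\"axler, Keevash and Sudakov \cite{BDKS} proved that $N_{\{\alpha\}}(d)\le 2d-2$ for every fixed $\alpha$ and all large $d$, with equality only for $\alpha=1/3$. Jiang, Tidor, Yao, Zhang and Zhao \cite{JTYZZ} then determined $\lim N_{\{\alpha\}}(d)/d$ for every $\alpha$.

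Less is known for several angles. The general bound for spherical codes in \cite{BDKS} gives
\[
N_A(d)\le\bigl(2^s(s-1)!+o(1)\bigr)d^s .
\]
For $s=2$ this is $(4+o(1))d^2$. In the other direction, Ganzhinov and Sz\"oll\H{o}si \cite{GS} found $2(d-1)(d-2)$ biangular lines with angle set $\{1/5,3/5\}$, and they also considered multiangular analogues. These two angles are studied further, in moderate dimensions, by Tricot \cite{T}. This leads to the following question.

\begin{question}\label{Q}
Among all prescribed sets of $s$ angles, which one admits the most lines in high dimensions, and how many lines does it admit?
\end{question}

We answer Question \ref{Q} exactly for every $s$. Put
\[
A_s=\Bigl\{\frac1{2s+1},\frac3{2s+1},\dots,\frac{2s-1}{2s+1}\Bigr\},\qquad
B_s=\Bigl\{0,\frac1s,\dots,\frac{s-1}s\Bigr\}.
\]
Let $\mathcal L_s(d)$ be the system of lines spanned by the vectors of squared length $2s+1$ in the lattice $\Z\oplus\sqrt2\,\Z^{d-1}$. These vectors have odd first coordinates, so their inner products are odd and the angle set is contained in $A_s$. Writing $r_n(t)$ for the number of vectors of squared length $t$ in $\Z^n$, we have
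\begin{equation}\label{eq:M}
M_s(d):=|\mathcal L_s(d)|=\sum_{j>0\text{ odd}}r_{d-1}\Bigl(s-\frac{j^2-1}2\Bigr)=\frac{2^s}{s!}\,d^s+O(d^{s-1}).
\end{equation}
We prove that $N_A(d)\le M_s(d)$ for every set $A$ of $s$ angles and all $d\ge d_0(A)$, and that $\mathcal L_s(d)$ is the only system attaining this bound (Theorem \ref{main}). If $0\in A$, the corresponding bound is $r_d(s)/2$, and it is attained only for $A=B_s$ (Theorem \ref{zero}). This gives a sharp reverse Minkowski theorem for vectors of a fixed length in integral lattices of large rank (Corollary \ref{lattices}).

Several ideas in the proof have earlier counterparts. The product bound of Section 3, and the accompanying condition on the gaps between inner products, are modelled on the theorem of Deza, Erd\H{o}s and Frankl \cite{DEF} on set systems with prescribed intersection sizes. Large regular simplices and the trace inequality for the rank are also the tools of \cite{BDKS}. Lemma \ref{decomp} is an elementary relative of the Dovbysh--Sudakov representation \cite{DS} and of the stable regularity lemma \cite{MS}. None of these results is assumed.

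Section 2 fixes the asymptotic language and decomposes a spherical code into homogeneous parts. Section 3 proves the asymptotic upper bound, for arbitrary spherical codes with finitely many inner products. Section 4 shows that line systems close to this bound come from integral lattices. Section 5 deduces the exact results.

\section{Preliminaries}

Let $L\subset[-1,1)$ be a fixed finite set which contains $-1$ and exactly $s\ge1$ nonnegative numbers $a_1<\dots<a_s$. Put
\[
a_{s+1}=1,\qquad \bar L=L\cup\{1\},\qquad \delta_i=a_{i+1}-a_i,\qquad \rho_i=1-a_i\qquad(1\le i\le s).
\]
Let $\gamma$ be the least distance between two elements of $\bar L$. An \emph{$L$-code} is a nonempty finite set of unit vectors in which distinct vectors have inner product in $L$.

In Sections 2--4 the dimension $d$ runs through an infinite increasing sequence. A \emph{code} $X$ means an $L$-code in $\R^d$ for each of these $d$. Subsets and elements of $X$ also depend on $d$, and all limits are taken as $d\to\infty$. The letters $\theta$ and $\eta$ denote positive constants. \emph{Almost all} means all but a proportion $o(1)$.

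We pass to subsequences freely. This is harmless, because an asymptotic bound holds whenever every subsequence has a further subsequence on which it holds. An estimate proved for every choice of an element or a subset is automatically uniform, since we may make the worst choice in each dimension.

\begin{definition}
A code $X$ has \emph{level} $i$, where $1\le i\le s+1$, if $\ip xy=a_i$ for almost all $(x,y)\in X\times X$. In this case put
\[
K_X(x,y)=\ip xy-a_i\qquad(x,y\in X).
\]
The code is \emph{regular} if the largest number of nonzero entries in a row of $K_X$ is $o(|X|)$.
\end{definition}

A code of level $s+1$ is eventually a single vector. A subset of $X$ of cardinality at least $\theta|X|$ has the same level as $X$. If the proportion of nonzero entries of $K_X$ is $\varepsilon$, deleting the rows with more than $\sqrt\varepsilon\,|X|$ nonzero entries leaves a regular code containing almost all of $X$.

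If $X$ has level $i\le s$, the symmetric matrix $K_X$ has trace $\rho_i|X|$ and rank at most $d+1$. The Cauchy--Schwarz inequality for its eigenvalues gives
\begin{equation}\label{eq:rank}
\sum_{x,y\in X}K_X(x,y)^2\ge\frac{\rho_i^2|X|^2}{d+1}.
\end{equation}

Let $m(X)$ be the centroid of $X$, and let $\Sigma_X$ be the average of $(x-m(X))(x-m(X))^T$ over $x\in X$. The operator norm is denoted by $\|\cdot\|$.

\begin{lemma}\label{centroid}
Let $X$ have level $i$ and put $m=m(X)$.
\begin{enumerate}
\item $|m|^2\to a_i$ and $\|\Sigma_X\|\le\|K_X\|/|X|\to0$.
\item If $z$ is a vector of bounded length, then $\ip zx=\ip zm+o(1)$ for almost all $x\in X$.
\item If $X'$ also has a level and $X\cup X'$ is a code, then $\ip m{m(X')}$ is within $o(1)$ of $\bar L$.
\item If $X$ is regular, then $\ip xm=a_i+o(1)$ and $\ip{x-m}{y-m}=K_X(x,y)+o(1)$, uniformly in $x,y\in X$.
\end{enumerate}
\end{lemma}
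\begin{proof}
The first limit and part 4 follow by averaging inner products. Let $\Pi$ be the projection onto the orthogonal complement of the all-ones vector in $\R^X$. The Gram matrix of the vectors $x-m$ is $\Pi K_X\Pi$, so $\|\Sigma_X\|\le\|K_X\|/|X|$. The Frobenius norm of $K_X$ is $o(|X|)$, which completes part 1. The mean square of $\ip z{x-m}$ is at most $\|\Sigma_X\|\,|z|^2$, which gives part 2. In the same way
\[
\ip x{x'}-\ip m{m(X')}=\ip{x-m}{x'}+\ip m{x'-m(X')}
\]
tends to zero in mean square on $X\times X'$. This gives part 3.
\end{proof}

\begin{lemma}\label{obtuse}
Let $v_1,\dots,v_k$ have squared length $\delta$ and pairwise nonpositive inner products. Then $\sum_l\ip z{v_l}^2\le2\delta|z|^2$ for every $z$. Equivalently, their Gram matrix has norm at most $2\delta$.
\end{lemma}
\begin{proof}
Put $b_l=\ip z{v_l}$ and sum over the indices with $b_l>0$. Then
\[
\sum b_l^2=\Bigl\langle z,\sum b_lv_l\Bigr\rangle\le|z|\Bigl(\delta\sum b_l^2\Bigr)^{1/2},
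\]
so this part of the sum is at most $\delta|z|^2$. The indices with $b_l<0$ are treated in the same way.
\end{proof}

The next lemma shows that every code splits into parts which have levels.

\begin{lemma}\label{decomp}
Let $Y$ be a code. After passing to a subsequence, there are finitely or countably many distinct vectors $u_k$ in $\ell^2$ and numbers $p_k>0$, all independent of $d$, and subsets $Y_k\subset Y$, with the following properties.
\begin{enumerate}
\item $\sum_kp_k=1$ and $|Y_k|/|Y|\to p_k$. Any two of the sets $Y_k$ are eventually disjoint.
\item For all $k$ and $l$ we have $\ip{u_k}{u_l}\in\bar L$, and $\ip y{y'}=\ip{u_k}{u_l}$ for almost all $(y,y')\in Y_k\times Y_l$.
\end{enumerate}
In particular, each $Y_k$ has a level.
\end{lemma}
\begin{proof}
Let $y,y'$ be independent and uniform in $Y$. Choose coordinates in which $\E\,yy^T$ is diagonal, with entries $\lambda_1\ge\lambda_2\ge\cdots$. Their sum is $1$. Regard $Y$ as a subset of the closed unit ball $B$ of $\ell^2$, and let $P_j$ be the projection onto the first $j$ coordinates. Then
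\begin{equation}\label{eq:tail}
\E\bigl(\ip y{y'}-\ip{P_jy}{P_jy'}\bigr)^2=\sum_{h>j}\lambda_h^2\le\frac1j .
\end{equation}
With the topology of coordinatewise convergence, $B$ is compact and metrizable. We may therefore assume that the uniform measures $\mu_d$ on $Y$ converge weakly to a probability measure $\nu$.

The distance from $\ip{P_ju}{P_ju'}$ to $\bar L$ is a continuous function on $B\times B$. By \eqref{eq:tail}, its integral with respect to $\nu\times\nu$ is at most $j^{-1/2}$. Letting $j\to\infty$ shows that $\ip u{u'}\in\bar L$ almost everywhere.

The norm topology on $B$ is separable and has the same Borel sets, so the support of $\nu$ in the norm topology has full measure. By continuity, $\ip u{u'}\in\bar L$ for all $u,u'$ in this support, including $u=u'$. Distances in the support thus take only finitely many values. Hence it is a discrete, at most countable set $\{u_k\}$, and the masses $p_k=\nu(\{u_k\})$ are positive and sum to $1$.

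For each $k$ and $j$ choose $0<r<1/j$ such that the set $U_{k,j}=\{u\in B:|P_j(u-u_k)|<r\}$ has $\nu$-null boundary. Then $\mu_d(U_{k,j})\to\nu(U_{k,j})$ as $d\to\infty$. Moreover $\nu(U_{k,j})\to p_k$ as $j\to\infty$, because $u_k$ lies in every $U_{k,j}$ and each other $u_l$ lies in only finitely many. Let $j$ tend to infinity with $d$ so slowly that $\mu_d(U_{k,j})\to p_k$ for every $k$, and put $Y_k=Y\cap U_{k,j}$. Part 1 follows.

On $Y_k\times Y_l$ we have $\ip{P_jy}{P_jy'}\to\ip{u_k}{u_l}$ uniformly. Part 2 now follows from \eqref{eq:tail} and the finiteness of $\bar L$.
\end{proof}

\section{An upper bound for spherical codes with prescribed inner products}

In this section we first bound the codes of a given level by a product with one factor for each level. We then show that the gaps $\delta_i$ of a large code are nondecreasing, which bounds the product. Put
\[
F_i=\prod_{j=i}^s\frac{2\delta_j}{\rho_j}\quad(1\le i\le s),\qquad F_{s+1}=1 .
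\]

\begin{proposition}\label{product}
Let $X$ be a code of level $i$.
\begin{enumerate}
\item $|X|\le(F_i+o(1))d^{s+1-i}$.
\item If $i\le s$ and $X$ is regular, then every row of $K_X$ has $O(d^{s-i})$ nonzero entries.
\item If $i\le s$ and $|X|\ge\theta d^{s+1-i}$, then, along a subsequence, $X$ has a subset of level $i+1$ and cardinality at least
\[
(1-o(1))\frac{\rho_i}{2\delta_i}\cdot\frac{|X|}d .
\]
\end{enumerate}
\end{proposition}
\begin{proof}
We use downward induction on $i$. The case $i=s+1$ is trivial. Let $i\le s$. We may assume that $X$ is regular, and we write $K=K_X$ and $m=m(X)$.

Take $x\in X$ and let $Y=\{y\in X:K(x,y)\ne0\}$. Suppose that $|Y|\ge\eta d^{s-i}$, and apply Lemma \ref{decomp} to $Y$. Put
\[
v_k=m(Y_k)-m,\qquad \tau_k=\ip{x-m}{v_k}.
\]
By part 4 of Lemma \ref{centroid},
\begin{equation}\label{eq:gram}
\ip{v_k}{v_l}\to\ip{u_k}{u_l}-a_i,\qquad |x-m|^2\to\rho_i .
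\end{equation}
By parts 2 and 4 of the same lemma, $K(x,y)=\tau_k+o(1)$ for almost all $y\in Y_k$. Since $K(x,y)\neq0$ on $Y$, we have $|\tau_k|\ge\gamma-o(1)$. So $v_k$ does not tend to zero, and \eqref{eq:gram} shows that $Y_k$ has level greater than $i$.

By induction, a code of level at least $i+2$ has $O(d^{s-i-1})$ elements, whereas $|Y_k|\ge(p_k-o(1))\eta d^{s-i}$. Hence every $Y_k$ has level exactly $i+1$. In particular $|Y_1|=O(d^{s-i})$, and so $|Y|=O(d^{s-i})$. Taking for $x$ a row with the most nonzero entries proves part 2.

The vectors $u_k$ are distinct and have squared length $a_{i+1}$. For $k\ne l$ the element $\ip{u_k}{u_l}$ of $\bar L$ is therefore smaller than $a_{i+1}$, so it is at most $a_i$. By \eqref{eq:gram}, the Gram matrix of any fixed finite number of the $v_k$ converges to a Gram matrix with diagonal $\delta_i$ and nonpositive entries elsewhere. Lemma \ref{obtuse} gives
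\[
\sum_{k\le k_0}\tau_k^2\le2\delta_i\rho_i+o(1)
\]
for each fixed $k_0$. Since $|\tau_k|\ge\gamma-o(1)$, there are only finitely many parts $Y_k$. They cover almost all of $Y$, so
\begin{equation}\label{eq:row}
\sum_{y\in X}K(x,y)^2=\sum_k|Y_k|\tau_k^2+o(|Y|)\le(2\delta_i\rho_i+o(1))\max_k|Y_k| .
\end{equation}

Now suppose that $|X|\ge\theta d^{s+1-i}$, and choose $x$ to maximize the left side of \eqref{eq:row}. By \eqref{eq:rank} this maximum is at least $\rho_i^2|X|/(d+1)$. As $|K(x,y)|\le2$, the assumption $|Y|\ge\eta d^{s-i}$ holds for a suitable $\eta$, and \eqref{eq:row} proves part 3. Part 1 follows from part 3 and the inductive bound for level $i+1$.
\end{proof}

\begin{proposition}\label{gaps}
Suppose that there is a code $X$ of level $i\le s$ with $|X|\ge\theta d^{s+1-i}$. Then $\delta_i\le\delta_{i+1}\le\dots\le\delta_s$.
\end{proposition}
\begin{proof}
By part 3 of Proposition \ref{product} it is enough to prove that $\delta_i\le\delta_{i+1}$ when $i\le s-1$. We may assume that $X$ is regular.

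\emph{Step 1: packing $X$ with clusters.} A \emph{$t$-group} is a set of $t$ vectors with pairwise inner product $a_{i+2}$ if $i+2\le s$, and is a single vector if $i+2=s+1$. A \emph{$t$-cluster} is a union of $t$ disjoint $t$-groups in which vectors from different groups have inner product $a_{i+1}$.

We claim that, for fixed $t$ and large $d$, every $X_0\subset X$ with $|X_0|\ge|X|/2$ contains a $t$-cluster. Suppose that this fails along a subsequence. The code $X_0$ has level $i$, so by Proposition \ref{product} it contains a regular code $W$ of level $i+1$ with $|W|\ge\eta d^{s-i}$. Choose groups in $W$ one after another. At each stage almost all elements of $W$ have inner product $a_{i+1}$ with all the vectors already chosen. By Proposition \ref{product} these elements include a code of level $i+2$. If $i+2\le s$, almost every $t$-tuple from this code is a $t$-group, and otherwise the code is itself a $t$-group. After $t$ stages we have a $t$-cluster, a contradiction.

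Thus a maximal family of disjoint $t$-clusters covers at least half of $X$ for large $d$. This remains true if $t$ tends to infinity sufficiently slowly, and we fix such a family. Each cluster then has level $i+1$, and each group has level $i+2$.

\emph{Step 2: a random inner product.} Choose a cluster $Y$ of the family and a group $Z$ of $Y$ uniformly at random. Let $(Y',Z')$ be an independent copy, and put
\[
w=m(Z)-m(Y),\qquad w'=m(Z')-m(Y'),\qquad T=\ip w{w'} .
\]
By symmetry $|w|^2=|m(Z)|^2-|m(Y)|^2$. This number is the same for all outcomes, is at most $1$, and tends to $\delta_{i+1}$. In particular
\begin{equation}\label{eq:T}
|T|\le1,\qquad T\le\delta_{i+1}+o(1).
\end{equation}
For $P,Q\subset X$ let $\sigma(P,Q)=\ip{m(P)}{m(Q)}-a_i$, which is the average of $K_X$ over $P\times Q$. Then
\begin{equation}\label{eq:four}
T=\sigma(Z,Z')-\sigma(Z,Y')-\sigma(Y,Z')+\sigma(Y,Y').
\end{equation}
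We record two properties of the five random variables in \eqref{eq:four}.

First, each has expected absolute value $O(1/d)$. Indeed, a uniform element of $Z$ or of $Y$ is uniform on a set of at least $|X|/2$ vectors, and each row of $K_X$ has $O(d^{s-i})=O(|X|/d)$ nonzero entries.

Second, by part 3 of Lemma \ref{centroid}, each of the four terms $\sigma(\cdot,\cdot)$ is uniformly within $o(1)$ of the finite set $\bar L-a_i$. Hence there are a constant $c>0$ and a quantity $h=o(1)$ such that each of the five variables always has absolute value at most $h$ or at least $c$.

Since $w$ and $w'$ are independent and identically distributed,
\[
\E\,T^2=\operatorname{tr}\bigl((\E\,ww^T)^2\bigr)\ge\frac{|w|^4}d,\qquad \E\,T^3=\bigl|\E\,w^{\otimes3}\bigr|^2\ge0 .
\]
The outcomes with $|T|\le h$ contribute at most $h\,\E|T|=o(1/d)$ to these two moments. Using $|T|\le1$ we obtain
\[
\PP(|T|\ge c)\ge\frac{\delta_{i+1}^2-o(1)}d,\qquad \PP(T\ge c)\ge c^3\,\PP(T\le-c)-o(1/d).
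\]
It follows that $\PP(T\ge c)\ge\eta'/d$ for a constant $\eta'>0$.

\emph{Step 3: removing the cross terms.} Condition on $Y$, $Y'$ and $Z'$. The covariance of the centroids of the groups of $Y$ is dominated by $\Sigma_Y$. So the conditional expectation of $T^2$ is at most $\|\Sigma_Y\|=o(1)$, and the conditional probability that $T\ge c$ is uniformly $o(1)$.

The event that $|\sigma(Y,Z')|\ge c$ or $|\sigma(Y,Y')|\ge c$ is determined by $Y,Y',Z'$ and has probability $O(1/d)$. Its intersection with $\{T\ge c\}$ therefore has probability $o(1/d)$. By symmetry the same holds for the event $|\sigma(Z,Y')|\ge c$.

Consequently there is an outcome in which $T\ge c$ and the last three terms of \eqref{eq:four} are $o(1)$. For this outcome $T=\sigma(Z,Z')+o(1)$ is within $o(1)$ of a positive element of $\bar L-a_i$, so $T\ge\delta_i-o(1)$. Comparison with \eqref{eq:T} gives $\delta_i\le\delta_{i+1}$.
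\end{proof}

If $\delta_1\le\dots\le\delta_s$, then $\rho_j=\delta_j+\dots+\delta_s\ge(s+1-j)\delta_j$. Hence
\begin{equation}\label{eq:fact}
F_1\le\frac{2^s}{s!},\quad\text{with equality if and only if }\delta_1=\dots=\delta_s .
\end{equation}

\begin{theorem}\label{codes}
Let $-\beta$ be the largest negative element of $L$, and put $\kappa=\lfloor1+a_1/\beta\rfloor$. Every code $C$ satisfies
\[
|C|\le(\kappa F_1+o(1))d^s,
\]
and $|C|=o(d^s)$ unless $\delta_1\le\dots\le\delta_s$. In all cases $|C|\le(\kappa2^s/s!+o(1))d^s$. If $|C|\ge\theta d^s$, then, along a subsequence, $C$ has a subset of level $1$ and cardinality at least $(1-o(1))|C|/\kappa$.
\end{theorem}
\begin{proof}
Suppose that $|C|\ge\theta d^s$, and apply Lemma \ref{decomp}. By Proposition \ref{product} all parts have level $1$. So the vectors $u_k$ have squared length $a_1$. Their mutual inner products are elements of $\bar L$ smaller than $a_1$, hence at most $-\beta$. For any $k_0$ of them,
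\[
0\le\Bigl|\sum u_k\Bigr|^2\le k_0a_1-k_0(k_0-1)\beta .
\]
There are thus at most $\kappa$ parts, which proves the last assertion. The others follow from Propositions \ref{product} and \ref{gaps} and from \eqref{eq:fact}.
\end{proof}

From now on let $A=\{a_1,\dots,a_s\}$ and $L=A\cup(-A)\cup\{-1\}$. The $2N$ unit vectors on $N$ lines with angles in $A$ form an $L$-code. Here $\kappa=2$ if $a_1>0$, and $\kappa=1$ if $a_1=0$.

\begin{corollary}\label{asym}
For every set $A$ of $s$ angles, $N_A(d)\le(2^s/s!+o(1))d^s$. If $0\in A$, then $N_A(d)\le(2^{s-1}/s!+o(1))d^s$.
\end{corollary}

\begin{remark}
For two angles $0<a_1<a_2$, Theorem \ref{codes} gives
\[
N_A(d)\le\Bigl(\frac{4(a_2-a_1)}{1-a_1}+o(1)\Bigr)d^2,
\]
and $N_A(d)=o(d^2)$ if $2a_2>1+a_1$.
\end{remark}

\section{Nearly extremal line systems and integral lattices}

We now study line systems which attain Corollary \ref{asym} asymptotically. Such a system turns out to contain a cross-polytope of almost full dimension. Its axes give integral coordinates for all the lines.

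\begin{proposition}\label{cross}
Let $Z$ be a code of level $s$ with $|Z|\ge(2-o(1))d$, and put $\delta=\delta_s$. Then there are a vector $f$ and $k=(1-o(1))d$ pairwise orthogonal vectors $e_1,\dots,e_k$ of squared length $\delta$ such that $f\pm e_j\in Z$ for all $j$.
\end{proposition}
\begin{proof}
We may assume that $Z$ is regular. The matrix $K=K_Z$ has diagonal $\delta$ and nonpositive entries elsewhere. Call distinct $z,y\in Z$ adjacent if $K(z,y)<0$. By part 2 of Proposition \ref{product} this graph has bounded degree.

By part 4 of Lemma \ref{centroid}, every principal submatrix of $K$ of bounded order is within $o(1)$ of a Gram matrix. Only finitely many such submatrices are possible, so for large $d$ they are all positive semidefinite.

Let $z$ have neighbours $y_1,\dots,y_r$. Put $b_l=-K(z,y_l)>0$ and $R(z)=\sum b_l^2$. Evaluating the quadratic form $K$ on the vector with coefficient $\delta$ at $z$ and coefficients $b_l$ at $y_l$ gives
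\[
0\le\delta\bigl(\delta^2-R(z)\bigr)+\sum_{l\ne l'}b_lb_{l'}K(y_l,y_{l'}).
\]
Hence $R(z)\le\delta^2$.

Suppose that $R(z)=\delta^2$. Then no two of the $y_l$ are adjacent, and the quadratic form vanishes on the vector above. This vector therefore lies in the kernel of the submatrix obtained by adjoining any further element $z'$:
\[
\delta K(z,z')+\sum_lb_lK(y_l,z')=0 .
\]
All terms are nonpositive, so $z'$ is adjacent to no $y_l$. Thus the component of $z$ is a star with centre $z$. If also $R(y_1)=\delta^2$, then $b_1=\delta$ and the component is a single edge.

By \eqref{eq:rank} the average of $\delta^2+R(z)$ is at least $\delta^2|Z|/(d+1)\ge(2-o(1))\delta^2$. Since $R$ takes only finitely many values, $R(z)=\delta^2$ for almost all $z$. Since the degrees are bounded, almost all $z$ share this property with all their neighbours. We obtain $k\ge(1-o(1))d$ pairs $\{z_j,z_j'\}$ with $\ip{z_j}{z_j'}=a_s-\delta$, where vectors from different pairs have inner product $a_s$.

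Put $e_j=(z_j-z_j')/2$ and $f_j=(z_j+z_j')/2$. Using $a_s=1-\delta$ we find that the $e_j$ are pairwise orthogonal of squared length $\delta$, and that $\ip{f_j}{f_l}=a_s$ for all $j$ and $l$, including $j=l$. So all the $f_j$ are equal.
\end{proof}

A lattice is \emph{integral} if all its inner products are integers.

\begin{proposition}\label{structure}
Let $C$ be the set of unit vectors on a line system with angles in $A$, and suppose that
\[
|C|\ge\bigl(\kappa2^s/s!-o(1)\bigr)d^s .
\]
Then $A=A_s$ or $A=B_s$. Along a subsequence there is an integral lattice $\Lambda\subset\R^d$, containing $(1-o(1))d$ orthonormal vectors, with the following property.
\begin{enumerate}
\item If $A=B_s$, then $\sqrt s\,C\subset\Lambda$.
\item If $A=A_s$, then there is a vector $g\perp\Lambda$ with $|g|^2=1/2$ such that
\[
\sqrt{s+1/2}\;C\subset\{jg+\lambda:\ j\text{ odd},\ \lambda\in\Lambda\}.
\]
\end{enumerate}
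\end{proposition}
\begin{proof}
By Theorem \ref{codes} and \eqref{eq:fact}, all the gaps $\delta_i$ have a common value $\delta$. Thus
\begin{equation}\label{eq:AP}
\bar L=\{\pm(a_1+j\delta):0\le j\le s\},\qquad a_1+s\delta=1 .
\end{equation}
Also, $C$ contains a regular code $X$ of level $1$ with $|X|\ge(2^s/s!-o(1))d^s$. We have $\rho_i/(2\delta_i)=(s+1-i)/2$. Applying part 3 of Proposition \ref{product} $s-1$ times gives a code $Z\subset X$ of level $s$ with $|Z|\ge(2-o(1))d$. Take $f,e_1,\dots,e_k$ from Proposition \ref{cross}. Since $f\pm e_j\in C$,
\begin{equation}\label{eq:pm}
\ip xf\pm\ip x{e_j}\in\bar L\qquad\text{for all }x\in C\text{ and all }j .
\end{equation}

\emph{Step 1: the typical vectors of $X$.} Let $P$ be the orthogonal projection onto the span of the $e_j$, and put $m=m(X)$. By part 2 of Proposition \ref{product}, the absolute row sums of $K_X$ are $O(|X|/d)$. This has two consequences.

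First, $\|\Sigma_X\|=O(1/d)$ by Lemma \ref{centroid}. The mean of $|(I-P)(x-m)|^2$ over $X$ is therefore at most $(d-k)\|\Sigma_X\|=o(1)$.

Second, $\ip m{f\pm e_j}=a_1+O(1/d)$. So $\ip m{e_j}=O(1/d)$ uniformly in $j$, and $|Pm|=o(1)$.

Moreover, by regularity, almost all $x\in X$ have inner product $a_1$ with both $f+e_1$ and $f-e_1$. Altogether, almost all $x\in X$ satisfy
\[
|x-m-Px|=o(1),\qquad \ip xf=a_1 .
\]
Call these vectors typical. For a typical $x$, \eqref{eq:pm} gives $a_1+|\ip x{e_j}|\in\bar L$. By \eqref{eq:AP} it follows that $Px=\sum n_je_j$ with integers $n_j$. Since $|x-m|^2\to1-a_1=s\delta$, we have $\sum n_j^2=s$ for large $d$.

\emph{Step 2: the angles.} Distinct vectors of $X$ are at distance at least $\sqrt{2\delta}$. So for large $d$ the map $x\mapsto Px$ is injective on the typical vectors. Only $O(d^{s-1})$ integer vectors of squared length $s$ have fewer than $s$ nonzero coordinates. Hence some typical vector $x^*$ has $s$ coordinates $n_j$ equal to $\pm1$.

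For this vector \eqref{eq:pm} gives $a_1-\delta\in\bar L$. This number is smaller than $a_1$, so by \eqref{eq:AP} it equals $-(a_1+j\delta)$ for some $j\ge0$. Thus $2a_1=(1-j)\delta$, and either $\delta=2a_1$ or $a_1=0$. By \eqref{eq:AP} these two cases are $A=A_s$ and $A=B_s$.

\emph{Step 3: the lattice.} Multiply all vectors by $\delta^{-1/2}$, keeping their names. The $e_j$ become orthonormal. The vectors of $C$ have squared length $s+\epsilon$ and inner products in $\Z+\epsilon$, where $\epsilon=0$ for $B_s$ and $\epsilon=1/2$ for $A_s$.

Let $x\in C$. By \eqref{eq:pm} we have $\ip x{e_j}\in\frac12\Z$. As $k\to\infty$, Bessel's inequality shows that $\ip x{e_j}=0$ for some $j$. Then \eqref{eq:pm} gives $\ip xf\in\Z+\epsilon$, and hence $\ip x{e_j}\in\Z$ for all $j$.

A subgroup of $\R^d$ with integral inner products is discrete, so it is a lattice. If $\epsilon=0$, let $\Lambda$ be generated by $C$ and the $e_j$.

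If $\epsilon=1/2$, put $g=x^*-Px^*$. Then $|g|^2=1/2$, and $j_x=2\ip xg$ is an odd integer for every $x\in C$. The vectors $\lambda_x=x-j_xg$ are orthogonal to $g$ and satisfy
\[
\ip{\lambda_x}{\lambda_y}=\ip xy-j_xj_y/2\in\Z,\qquad \ip{\lambda_x}{e_j}=\ip x{e_j}\in\Z .
\]
Let $\Lambda$ be generated by the $\lambda_x$ and the $e_j$.
\end{proof}

\section{The largest line systems with prescribed angles}

It remains to count vectors in the lattices of Proposition \ref{structure}. Let $r_\Lambda(t)$ be the number of vectors of squared length $t$ in $\Lambda$.

\begin{lemma}\label{count}
Fix an integer $t\ge1$. Let $\Lambda$ be an integral lattice of rank at most $n$ which contains $(1-o(1))n$ orthonormal vectors, where $n\to\infty$. For large $n$ we have $r_\Lambda(t)\le r_n(t)$, with equality only if $\Lambda\cong\Z^n$.
\end{lemma}
\begin{proof}
Vectors of length one split off from an integral lattice. So $\Lambda=\Z^k\oplus\Lambda'$, where $\Lambda'$ has no vectors of length one and has rank at most $\ell=n-k=o(n)$. If $\ell=0$, then $\Lambda\cong\Z^n$. Suppose that $\ell\ge1$.

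The vectors of squared length $j$ in $\Lambda'$ span lines with angles in $B_j$. By Corollary \ref{asym} and the monotonicity of $N_{B_j}(\ell)$ in $\ell$, we have $r_{\Lambda'}(j)=O(\ell^j)$, with a constant depending only on $j$. Hence
\[
r_\Lambda(t)=r_k(t)+\sum_{j=2}^tr_{\Lambda'}(j)\,r_k(t-j)=r_k(t)+O(\ell^2n^{t-2}).
\]
On the other hand,
\[
r_n(t)\ge r_k(t)+2\ell\,r_k(t-1)\ge r_k(t)+2^t\ell\binom k{t-1}.
\]
Since $\ell=o(n)$, this gives $r_\Lambda(t)<r_n(t)$ for large $n$.
\end{proof}

We can now answer Question \ref{Q}.

\begin{theorem}\label{main}
Let $A\subset[0,1)$ have $s\ge1$ elements. There is $d_0(A)$ such that
\[
N_A(d)\le M_s(d)\qquad\text{for all }d\ge d_0(A).
\]
For these $d$, equality holds if and only if $A=A_s$, and then every extremal line system is isometric to $\mathcal L_s(d)$. If $A\ne A_s$, then $\limsup N_A(d)/d^s<2^s/s!$.
\end{theorem}
\begin{proof}
Suppose that $\limsup N_A(d)/d^s\ge2^s/s!$. Corollary \ref{asym} shows that $0\notin A$, so $\kappa=2$, and Proposition \ref{structure} gives $A=A_s$. This proves the last assertion. By \eqref{eq:M} it also shows that $N_A(d)<M_s(d)$ for $A\ne A_s$ and large $d$.

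Let $A=A_s$. Suppose that for infinitely many $d$ there is a line system $\mathcal L$ with angles in $A_s$ and $|\mathcal L|\ge M_s(d)$ which is not isometric to $\mathcal L_s(d)$. Apply Proposition \ref{structure}. The lattice $\Lambda$ is orthogonal to $g$, so it has rank at most $d-1$. Each line of $\mathcal L$ contains a vector $jg+\lambda$ with $j$ positive and odd, $\lambda\in\Lambda$ and $j^2/2+|\lambda|^2=s+1/2$. By Lemma \ref{count} and \eqref{eq:M}, for large $d$,
\[
|\mathcal L|\le\sum_{j>0\text{ odd}}r_\Lambda\Bigl(s-\frac{j^2-1}2\Bigr)\le M_s(d).
\]
Both inequalities must be equalities. The term $j=1$ forces $\Lambda\cong\Z^{d-1}$, and all the vectors $jg+\lambda$ of squared length $s+1/2$ must occur. After multiplication by $\sqrt2$, these are the vectors defining $\mathcal L_s(d)$. This is a contradiction.
\end{proof}

\begin{theorem}\label{zero}
Let $A\subset[0,1)$ have $s\ge1$ elements, one of which is $0$. For all sufficiently large $d$,
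\[
N_A(d)\le r_d(s)/2 .
\]
For these $d$, equality holds if and only if $A=B_s$, and then every extremal line system is isometric to the one spanned by the vectors of squared length $s$ in $\Z^d$.
\end{theorem}
\begin{proof}
The vectors of squared length $s$ in $\Z^d$ span $r_d(s)/2=(2^{s-1}/s!+o(1))d^s$ lines with angles in $B_s$. Consider line systems with angles in $A$ and at least $r_d(s)/2$ lines, for infinitely many $d$. Here $\kappa=1$, so Proposition \ref{structure} applies. It shows that $A=B_s$ and that, along a subsequence, the lines are spanned by vectors of squared length $s$ in a lattice $\Lambda$ satisfying the hypotheses of Lemma \ref{count} with $n=d$. For large $d$ that lemma forces $\Lambda\cong\Z^d$, and all the vectors of squared length $s$ must occur.
\end{proof}

Regev and Stephens-Davidowitz \cite{RS} proved that $r_\Lambda(s)\le2\binom{d+2s-2}{2s-1}$ for every integral lattice $\Lambda$ of rank $d$. For fixed $s$ and large $d$, Theorem \ref{zero} with $A=B_s$ gives the exact maximum.

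\begin{corollary}\label{lattices}
For every $s\ge1$ and all sufficiently large $d$, every integral lattice $\Lambda$ of rank $d$ satisfies $r_\Lambda(s)\le r_d(s)$. Equality holds only if its vectors of squared length $s$ form an isometric copy of those of $\Z^d$.
\end{corollary}

We close with the first cases and the limits of the results.

\begin{remark}
We have $M_1(d)=2(d-1)$, $M_2(d)=2(d-1)(d-2)$ and $M_3(d)=8\binom{d-1}3$. For $s\ge4$ vectors with larger coordinates appear, and $M_s(d)>2^s\binom{d-1}s$. For angles $\{0,\alpha\}$, Theorem \ref{zero} gives the bound $d(d-1)$, attained only by the root system $D_d$.
\end{remark}

\begin{remark}
The dimension has to be large. There are $456$ lines in $\R^{15}$ with angle set $A_2$ \cite{GS,T}, while $M_2(15)=364$. Our proof uses compactness and gives no explicit value of $d_0(A)$.
\end{remark}

\begin{remark}
The angles have to be fixed. The equiangular lines of \cite{dC} exceed $M_1(d)$, and the $d(d+2)$ biangular lines of \cite{G} exceed $d(d-1)$, in infinitely many dimensions. We do not determine the maximum when the angles may depend on $d$. The restriction to real lines is also necessary. The vectors $e_i-\omega e_j$, where $e_1,\dots,e_d$ is the standard basis of $\mathbb C^d$, $i<j$ and $\omega^3=1$, span $3d(d-1)/2$ complex lines with angle set $\{0,1/2\}$.
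\end{remark}

\end{document}
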